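# A Finiteness Principle for Sums of Squares

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a function on an arbitrary subset of $\mathbb R^n$. We prove that $f$ is a sum of squares of $C^{m,\omega}$ functions if and only if its restrictions to sets of at most $k^\#(m,n)$ points are such sums, with uniformly bounded norms. The number of squares needed is bounded in terms of $m$ and $n$. In particular, the ring $C^m(\mathbb R^n)$ has finite Pythagoras number. The finiteness principle also holds for smooth factorizations $A=FF^*$ of matrix functions.

**Contents.** 1. Introduction · 2. Notation and Preliminaries · 3. Jets of Solutions on Small Sets · 4. Plan for the Proof · 5. The Inductive Hypothesis · 6. Auxiliary Jets · 7. The CZ Lengthscale and Local Solutions · 8. A Partition of Unity · 9. Proofs of the Main Theorems · 10. An Example in the Plane

## 1. Introduction

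Suppose that a nonnegative function $f$ is given on $\mathbb R^n$, or only on a subset $E$. When is $f=F_1^2+\dots+F_N^2$ for some $C^m$ functions $F_j$? What is the least size of such a representation? Does a fixed number of squares always suffice?

For a positive semidefinite matrix function $A$, the corresponding problem is to write $A=FF^*$ with $F$ smooth and rectangular. This factorization puts a degenerate elliptic operator in Hörmander's form [H].

These questions are a differentiable counterpart of Hilbert's seventeenth problem. Since the work of Fefferman and Phong [FP], they have been studied through sufficient conditions and counterexamples, which we recall below. We give a necessary and sufficient condition for all $m$ and $n$, and we bound the number of squares.

Fix $m\ge0$ and $n,d\ge1$, and put
$$D=d\binom{m+n}{n},\qquad k^\#=2^{1+D(D+1)/2}.$$
A *modulus* is a nondecreasing function $\omega:(0,\infty)\to(0,\infty)$ with $\omega(0+)=0$, $\omega(1)=1$ and $\omega(t)/t$ nonincreasing.

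Our functions $F$ take values in real matrices with $d$ rows and any finite number of columns. We write $F^*$ for the transpose and $|F|$ for the Hilbert–Schmidt norm. When $d=1$, $FF^*$ is the sum of the squares of the entries. For $F\in C^m(U)$, set
$$[F]_U=\max_{|\alpha|=m}\ \sup_{x\ne y\in U}\frac{|\partial^\alpha F(x)-\partial^\alpha F(y)|}{\omega(|x-y|)},\qquad \|F\|_U=\max\Big([F]_U,\ \max_{|\alpha|\le m}\sup_U|\partial^\alpha F|\Big).$$
The norm of $C^{m,\omega}(\mathbb R^n)$ is $\|F\|=\|F\|_{\mathbb R^n}$. A constant is *universal* if it depends only on $m,n,d$.

**Theorem 1 (Finiteness principle).** *There are universal constants $C,N$ with the following property. Let $\omega$ be a modulus and let $E\subset\mathbb R^n$. For each $x\in E$, let $K(x)$ be a closed convex set of symmetric $d\times d$ matrices. Suppose that for each $S\subset E$ with $\#S\le k^\#$ there is $F^S$ such that*
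$$\|F^S\|\le M,\qquad F^S(x)F^S(x)^*\in K(x)\quad(x\in S).$$
*Then there is $F$ with $N$ columns such that*
$$\|F\|\le CM,\qquad F(x)F(x)^*\in K(x)\quad(x\in E).$$

The choice $K(x)=\{f(x)\}$ or $\{A(x)\}$ answers the first two questions for $C^{m,\omega}$. The test on each $S$ is then explicit. For polynomials $Q_y$ ($y\in S$) of degree at most $m$, put
$$\Delta(y,z)=\max_{|\alpha|\le m}\frac{|\partial^\alpha(Q_y-Q_z)(y)|}{|y-z|^{m-|\alpha|}}.$$
By Whitney's theorem, up to a universal factor in $M$, the test asks for polynomials satisfying
$$Q_y(y)Q_y(y)^*\in K(y),\qquad |\partial^\alpha Q_y(y)|\le M\quad(|\alpha|\le m),\tag{1.1}$$
and $\Delta(y,z)\le M\omega(|y-z|)$. These conditions are linear in the Gram matrix of the rows of the coefficients. So the test is a semidefinite program of bounded size.

**Theorem 2 (The number of squares).** *Let $C,N$ be as in Theorem 1.*

*(a) If $\|F\|<\infty$, where $F$ may have infinitely many columns, then $FF^*=\tilde F\tilde F^*$ for some $\tilde F$ with $N$ columns and $\|\tilde F\|\le C\|F\|$.*

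*(b) On a smooth $n$-manifold, every finite sum of squares of $C^m$ functions is a sum of $(n+1)N$ such squares. Here $d=1$.*

Thus $C^m(\mathbb R^n)$ has finite Pythagoras number, unlike $\mathbb R[x,y]$ [CDLR]. For $n\ge3$ the bound must depend on $m$. Indeed, a form of degree $2m$ that is a sum of $N$ squares of $C^m$ functions is a sum of $N$ squares of forms, by Taylor's theorem, and the examples of [CDLR] can be homogenized.

There is also a criterion for $C^m$ in which no modulus appears. Let $q=(k^\#)^2$. For positive numbers $M,\gamma_1,h_1,\dots,\gamma_q,h_q$, let $\Phi$ be this statement:

> Every $S\subset E$ with $\#S\le k^\#$ carries polynomials satisfying (1.1), with $\Delta(y,z)\le M$ for all distinct $y,z\in S$, and with $\Delta(y,z)\le\gamma_i$ whenever $|y-z|\le h_i$.

**Theorem 3 (Criterion for $C^m$).** *Let $K$ be as in Theorem 1, with $E$ compact. There is $F\in C^m(\mathbb R^n)$ with $FF^*\in K$ on $E$ if and only if*
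$$\exists M\ \forall\gamma_1\,\exists h_1\cdots\forall\gamma_q\,\exists h_q:\ \Phi.$$

**Corollary 1.** *Among the polynomials of a given degree, those that agree on the closed unit ball with a sum of squares of $C^m$ functions form an effectively computable semialgebraic set.*

The last result shows that compatibility between different points is a real obstruction. For $t=k+\gamma$ with $k$ an integer and $0<\gamma\le1$, let $\mathcal C^t$ denote the Hölder class $C^{k,\gamma}$.

**Proposition 1.** *For each $s>2$ there is a nonnegative $f\in\mathcal C^{2s}$ on the unit disc of $\mathbb R^2$ that is not a sum of squares of $\mathcal C^s$ functions near the origin.*

We now describe the proof of Theorem 1. It follows the scheme that Fefferman, Israel and Luli used to construct linear Sobolev extension operators [FIL1], which develops that of Fefferman [F]. A local problem receives a *label* recording the directions in which a solution is free to move. One argues by induction on the label.

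**Step 1.** At each point, use the free directions to normalize a jet of a prospective solution.

**Step 2.** Descend in scale until the normalized jets cease to be consistent.

**Step 3.** At that scale there is an easier label, so induction gives a local solution near the normalized jet.

**Step 4.** Patch the local solutions.

In [FIL1] this scheme carries linearity and assisted bounded depth through boundedly many generations. Here it carries a bound on the number of columns.

The new difficulty is that the condition $FF^*\in K$ is not convex in $F$. An average of solutions becomes a solution once columns recording the variance are added. That suffices for Step 4. In Step 1, however, the new columns would have to be normalized in their turn.

We therefore add an outer induction on the number $\ell$ of large singular values of a jet. Either a further singular value appears, which is progress, or the new columns can be rotated into the first $\ell$. In the second case the admissible jets form a set that is convex up to a small relative error at all relevant scales. That is enough for Steps 1–3. The keystone cubes of [FIL1] are not needed.

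We close with earlier work. Fefferman and Phong proved that a nonnegative $C^{3,1}$ function is a sum of boundedly many squares of $C^{1,1}$ functions [FP, Gu]. Bony proved that a nonnegative $C^{2m}$ function on an interval is a sum of two squares of $C^m$ functions [B]. For $n\ge4$, there are nonnegative $C^\infty$ functions that are not sums of squares of $C^2$ functions [BBCP].

Further sufficient conditions, and counts of squares under such conditions, are due to Korobenko and Sawyer [KS], MacDonald [M], and Marteau-Ferey, Bach and Rudi [MBR]. These results assume more smoothness than a sum of squares need have. We know of no earlier characterization for general $m,n$, and of no bound valid for all sums of squares.

The counterexamples in [BBCP] come from nonnegative polynomials that are not sums of squares. In two variables there are no such polynomials of degree four. We have not seen the range $2<s\le3$ of Proposition 1 in the literature.

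Finiteness principles for *convex* constraints on $F$ are proved in [FIL2]. Our use of Helly's theorem comes from [F, FIL2], and Lemma 3.1 adapts an argument of Bierstone–Milman [BM] and Shvartsman [S]. The use of invariant subspaces in place of sets of multi-indices comes from [CFIK]. Our approximate convexity resembles Michael's paraconvexity [Mi].

## 2. Notation and Preliminaries

### 2.1. Notation

Until §5.2, constants $c,C$ are universal. In particular, they do not depend on $\omega$ or on the number of columns. Balls are open, and $B=B(0,1)$.

We append zero columns to matrices whenever convenient. The symbol $(F_1,F_2)$ denotes two matrices placed side by side. A *rotation* of $F$ is $FO$, with $O$ a constant orthogonal matrix. Rotations preserve $FF^*$ and all our norms.

The *rank* of $F$ is the dimension of the space of functions spanned by its columns. If the rank is $N$, some rotation has only $N$ nonzero columns.

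Let $\mathcal P$ be the $D$-dimensional space of $\mathbb R^d$-valued polynomials of degree at most $m$, with
$$|P|^2=\sum_\alpha|\partial^\alpha P(0)|^2/\alpha!.$$
Homogeneous polynomials of different degrees are orthogonal. Also $\langle\partial_jP,P'\rangle=\langle P,z_jP'\rangle$ when $\deg P'<m$.

A *jet* is a matrix polynomial $Q=(Q_1,\dots,Q_N)\in\mathcal P^N$, with $|Q|^2=\sum|Q_i|^2$. An example is the Taylor polynomial $J_xF$ of degree $m$.

Viewed as a map $\mathbb R^N\to\mathcal P$, a jet has singular values $\sigma_1(Q)\ge\sigma_2(Q)\ge\cdots$. They are $1$-Lipschitz functions of $Q$, and $\sigma_{D+1}=0$. We set $\sigma_0=\infty$. The *Gram form* of $Q$ is
$$G(Q)=\sum_iQ_i\otimes Q_i\in\operatorname{Sym}^2\mathcal P.$$
Two jets have the same Gram form exactly when they are rotations of each other. If $G(Q)\ge tG(Q')$, then $\sigma_j(Q)\ge\sqrt t\,\sigma_j(Q')$.

Define
$$T_{x,r}F=\frac{F(x+r\,\cdot)}{r^m\omega(r)},\qquad |Q|_{x,r}=|T_{x,r}Q|,\qquad\|F\|_{x,r}=\|T_{x,r}F\|_B.$$
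The last norm is computed with the modulus $\omega(r\,\cdot)/\omega(r)$.

### 2.2. Preliminaries

For $r\le s$ and $|x-y|\le r$,
$$|Q|_{x,s}\le|Q|_{x,r}\le(s/r)^{m+1}|Q|_{x,s},\qquad|Q|_{y,r}\le C|Q|_{x,r}.\tag{2.1}$$
By the min–max principle, the same inequalities hold with $\sigma_j(T_{x,r}Q)$ in place of $|Q|_{x,r}$.

If $F$ is defined on a ball $U$, Taylor's theorem gives
$$|J_xF-J_yF|_{x,r}\le C[F]_U,\qquad\|F-J_xF\|_{x,r}\le C[F]_U.\tag{2.2}$$
The first estimate holds for $x,y\in U$ with $|x-y|\le r$, and the second when $B(x,r)\subset U$.

For jets, $\|Q\|_{x,r}$ and $|Q|_{x,r}$ are comparable. Multiplication by a scalar function $\theta$ is bounded for $\|\cdot\|_{x,r}$ if $|\partial^\alpha\theta|\le Cr^{-|\alpha|}$ for $|\alpha|\le m+1$.

We use the classical Whitney–Glaeser extension theorem [G], [St, Ch. VI] in the following form.

> Let $S$ be finite, and suppose $|Q_y-Q_z|_{y,|y-z|}\le M$ for distinct $y,z\in S$. Then some $F$ has $J_yF=Q_y$ on $S$ and $[F]_{\mathbb R^n}\le CM$. If also $|Q_y|_{y,1}\le M$, one can arrange $\|F\|\le CM$.

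Its proof applies, with the same constants, to functions with values in any Euclidean space.

### 2.3. Mixtures

Given matrices $F_1,\dots,F_p$ of the same size and weights $t_i\ge0$ with sum $1$, put $\bar F=\sum t_iF_i$. Their *mixture* is
$$F=\big(\bar F,\ \sqrt{t_1}(F_1-\bar F),\dots,\sqrt{t_p}(F_p-\bar F)\big).$$
Expanding the product gives
$$FF^*=\sum t_iF_iF_i^*.\tag{2.3}$$

For constant weights, the same expansion gives $\|F\|_U^2\le\sum t_i\|F_i\|_U^2$, and likewise for $[\,\cdot\,]_U$. It also shows that the mixture $Q$ of jets $Q_i$ satisfies
$$G(Q)=\sum t_iG(Q_i),\qquad|Q-P|_{x,r}^2=\sum t_i|Q_i-P|_{x,r}^2\tag{2.4}$$
for any jet $P$ of the same size as the $Q_i$.

## 3. Jets of Solutions on Small Sets

*Local data* consist of a modulus $\omega$, a finite set $E\subset B$, and convex sets $K(y)$ for $y\in E$. A function $F$ is a *solution on $S$* if $F(y)F(y)^*\in K(y)$ for all $y\in E\cap S$. A *test set* is a subset of $E$ with at most $k^\#$ points.

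Multiplication of $F$ by $\lambda>0$ replaces $K$ by $\lambda^2K$. Similarly, $T_{x,r}$ carries the data in $B(x,r)$ to local data with modulus $\omega(r\,\cdot)/\omega(r)$. We call these the *rescaled data*.

A jet $P$ is *$M$-feasible* if each test set admits a solution $F$ with $\|F-P\|_B\le M$. In that case every rotation of $P$ is $M$-feasible, and every jet $P'$ is $(M+C|P-P'|)$-feasible.

For $x\in B$, let $\Gamma(x,M)$ be the set of jets $Q$ such that each test set admits a solution $F$ with $[F]_B\le M$ and $J_xF=Q$. Membership depends only on $G(Q)$. By §2.3,
$$Q_i\in\Gamma(x,M_i),\quad G(Q)=\sum t_iG(Q_i)\quad\Longrightarrow\quad Q\in\Gamma\Big(x,\big(\textstyle\sum t_iM_i^2\big)^{1/2}\Big).\tag{3.1}$$

Write $D'=D(D+1)/2$ for the dimension of $\operatorname{Sym}^2\mathcal P$.

**Lemma 3.1.** *Let $S\subset B$ have $k$ points, and let $\mathcal G(y)\subset\operatorname{Sym}^2\mathcal P$ be convex for each $y\in S$. Say that $F$ fits $S'\subset S$ if $G(J_yF)\in\mathcal G(y)$ for all $y\in S'$. Suppose that every $S'$ with at most $k^\#$ points is fitted by some $F$ with $[F]_B\le M$. Then $S$ is fitted by some $F$ with $[F]_B\le C(k)M$.*

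*Proof.* We induct on $k>k^\#$. Thus every proper subset is fitted with seminorm at most $M'=C(k-1)M$.

A set of between $2$ and $k$ points splits into two nonempty parts whose distance is at least $1/k$ times its diameter. To see this, project onto a diameter and cut at the largest gap. Split $S$ in this way, call the smaller part $S_1$, and repeat inside the larger part until one point $x_0$ remains.

We obtain parts $S_1,\dots,S_p$ with $p\ge\log_2k>D'+1$. If $y$ and $z$ lie in different parts, both are within $k|y-z|$ of $x_0$.

Let $\mathcal D_i$ be the set of forms $G(J_{x_0}F)$, where $F$ fits $S_i\cup\{x_0\}$ and $[F]_B\le M'$. It is convex by §2.3. Any $D'+1$ of these sets intersect, because together they involve a proper subset of $S$. By Helly's theorem, they all intersect.

After rotations, we therefore have functions $F_i$ fitting $S_i\cup\{x_0\}$ with a common jet at $x_0$. Put $Q_y=J_yF_i$ for $y\in S_i\cup\{x_0\}$. Estimates (2.1) and (2.2) give $|Q_y-Q_z|_{y,|y-z|}\le Ck^{m+1}M'$, where we pass through $x_0$ if $y,z$ lie in different parts. Now apply the Whitney–Glaeser theorem. ∎

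**Lemma 3.2.** *Let $x\in B$, let $r>0$, and let $P$ be a jet. Suppose that each test set admits a solution with $[F]_B\le M$ and $|J_xF-P|_{x,r}\le M$. Then some $Q\in\Gamma(x,CM)$ satisfies $|Q-P|_{x,r}\le M$.*

*Proof.* The set $\mathcal G=\{G(Q):|Q-P|_{x,r}\le M\}$ is convex by (2.4). The requirement $F(y)F(y)^*\in K(y)$ is a convex condition on $G(J_yF)$.

Let $S\subset E$ have at most $(D'+1)k^\#$ points. Apply Lemma 3.1 to $S\cup\{x\}$, imposing $\mathcal G$ as an additional condition at $x$. We get a solution on $S$ with $[F]_B\le CM$ and $G(J_xF)\in\mathcal G$.

For each test set, consider the convex set of forms $G(J_xF)\in\mathcal G$ arising from its solutions with $[F]_B\le CM$. We have shown that any $D'+1$ of these finitely many sets intersect. Helly's theorem gives a common point, which is the required $G(Q)$. ∎

Lemma 3.2 and (2.2) yield a universal $C_0\ge2$ with the following properties, for $x,y\in B$.

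**(Γ1)** If $P$ is $M$-feasible, some $Q\in\Gamma(x,C_0M)$ has $|Q-P|\le C_0M$.

**(Γ2)** If $P\in\Gamma(y,M)$ and $|x-y|\le r$, some $Q\in\Gamma(x,C_0M)$ has $|Q-P|_{x,r}\le C_0M$.

**(Γ3)** If $Q\in\Gamma(x,M)$ and $B(x,r)\subset B$, then $T_{x,r}Q$ is $C_0M$-feasible for the rescaled data.

## 4. Plan for the Proof

### 4.1. The Rank Lemma

We prove the following statement by downward induction on $\ell=D+1,\dots,0$.

**Rank Lemma for $\ell$.** *There is a universal $\Theta_\ell\ge1$ such that the following holds for all local data. If $M>0$, $Q$ is $M$-feasible, and $\sigma_\ell(Q)\ge\Theta_\ell M$, then there is a solution $F$ on $U=B(0,1/\Theta_\ell)$ with rank at most $\Theta_\ell$ and $\|F-Q\|_U\le\Theta_\ell M$.*

For $\ell=D+1$ it is vacuous. For $\ell=0$ it is a local form of Theorem 1.

Through §8, fix $0\le\ell\le D$ and assume the Rank Lemma for $\ell+1$. Put $\mathcal V=\mathcal P^\ell$. When we write a jet as $Q=(Q',Q'')$, the block $Q'\in\mathcal V$ consists of its first $\ell$ columns.

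### 4.2. Order Relation on Labels

A *list* is a finite sequence $X=(X_i)$ in $\mathcal V$. Let $\pi_{\le j}$ denote truncation to degree $j$. The *label* of $X$ is
$$\mathcal A(X)=\big(\dim\pi_{\le j}(\operatorname{span}X)\big)_{j=0,\dots,m}.$$
One label is *easier* than another if it is lexicographically larger. There are finitely many labels.

Matrix rank is lower semicontinuous. Hence, among lists of a fixed length, those with label easier than a given label form an open set.

### 4.3. The Main Lemma

A *problem* consists of local data and a *base* $P\in\mathcal V$.

- The problem *carries* $(X,\epsilon)$ if $\sigma_\ell(P)\ge1/\epsilon$ and the jets $P$ and $P+X_i$ are all $\epsilon$-feasible.
- It is *$\Theta$-solvable*, for $\Theta\ge1$, if there is a solution $F$ on $U=B(0,1/\Theta)$ with rank at most $\Theta$ and $\|F-P\|_U\le\Theta$.
- A list $X$ is *tame* if there are $\epsilon>0$ and $\Theta$ such that every problem carrying $(X,\epsilon)$ is $\Theta$-solvable.

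**Main Lemma for $\mathcal A$.** *Every list with label $\mathcal A$ is tame.*

We check that tameness of the empty list implies the Rank Lemma for $\ell$. Let $\epsilon$ be the constant for that list, and let $Q$ be $M$-feasible.

If $\sigma_{\ell+1}(Q)\ge\Theta_{\ell+1}M$, use the Rank Lemma for $\ell+1$. Otherwise, rotate so that $Q=(P,Q'')$, with $\sigma_\ell(P)=\sigma_\ell(Q)$ and $|Q''|\le CM$. Then $P$ is $C'M$-feasible.

After multiplication by $\epsilon/(C'M)$, the problem with base $P$ carries $(\emptyset,\epsilon)$, provided that $\sigma_\ell(Q)\ge C'\epsilon^{-2}M$. Solve it, and undo the multiplication and the rotation. This proves the Rank Lemma for $\ell$, with $\Theta_\ell$ large enough.

### 4.4. Technical Lemmas

**Lemma 4.1 (Compression).** *Let $R=(R',R_1,\dots,R_p)$ be a jet divided into blocks, with $R'\in\mathcal V$ and $\sigma_\ell(R')\ge1/\epsilon$. Suppose that all columns of $R$ lie in one $\ell$-dimensional subspace of $\mathcal P$. Write $R_i=R'Z_i$, and define*
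$$\widehat R=R'(I+Z)^{1/2}\in\mathcal V,\qquad Z=\sum Z_iZ_i^*.$$
*Then $G(\widehat R)=G(R)$, and for all $x,r$,*
$$|\widehat R-R'|_{x,r}\le\epsilon\sum_i|R_i|\,|R_i|_{x,r}.$$

*Proof.* The columns of $R'$ are a basis of the subspace. So the constant matrices $Z_i$ exist, and $|Z_i|\le\epsilon|R_i|$. The Gram forms agree by the definition of $Z$. Finally,
$$\widehat R-R'=\sum_iR_iZ_i^*\big(I+(I+Z)^{1/2}\big)^{-1},$$
and the last factor has operator norm at most $1$. ∎

**Lemma 4.2 (Discarding columns).** *Let $a\ge1$ and $\epsilon\le c/a$. Consider a problem with $\sigma_\ell(P)\ge1/\epsilon$ that is not $Ca$-solvable. If $Q=(Q',Q'')$ is $M$-feasible, with $0<M\le1$ and $|Q-P|\le a$, then $Q'$ is $C(M+a^2\epsilon)$-feasible.*

*Proof.* We have $\sigma_{\ell+1}(Q)<\Theta_{\ell+1}M$, since otherwise the Rank Lemma for $\ell+1$ would make the problem $Ca$-solvable. Hence $|Q-\Pi Q|\le CM$ for some orthogonal projection $\Pi$ of $\mathcal P$ of rank $\ell$.

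The jet $\Pi Q$ is $CM$-feasible. Also $|\Pi Q''|\le a$ and $\sigma_\ell(\Pi Q')\ge1/(2\epsilon)$. By Lemma 4.1, its compression is a rotation of $\Pi Q$ lying within $2a^2\epsilon$ of $\Pi Q'$. The conclusion follows. ∎

## 5. The Inductive Hypothesis

Fix a label $\mathcal A$, and assume that every list with an easier label is tame. For the easiest label this assumption is vacuous, so the argument below includes the base case.

### 5.1. Reduction to a Graded Module

Suppose that a problem carries $(X,\epsilon)$, with $\epsilon$ small. Mixtures of the jets $P$ and $P+X_i$ are $\epsilon$-feasible, by §2.3. Apply Lemma 4.2 to them. With a constant $C_X$ determined by $X$, either the problem is $C_X$-solvable, or
$$P+Y\ \text{ is }C_X\epsilon\text{-feasible for all }Y\in\operatorname{conv}(\{0\}\cup X).\tag{5.1}$$
When proving that $X$ is tame, we may therefore assume (5.1).

**Lemma 5.1.** *Each of the following conditions implies that $X$ is tame.*

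*(a) Some tame list $X'$ lies in $\operatorname{span}X$.*

*(b) Each $X_i$ is a homogeneous term $e_i$ plus terms of higher degree, and $(e_i)$ is tame.*

*(c) The list $X$ contains $\pm e$, where $\deg e<m$, and $(X,z_je)$ is tame for some coordinate $z_j$.*

*Proof.* (a) Choose $Y_0$ in the relative interior of the convex hull in (5.1). Choose $0<\lambda\le1$ so that all $Y_0+\lambda X_i'$ lie in this hull. Replace the base by $P+Y_0$ and multiply by $1/\lambda$. The new problem carries $(X',C\epsilon)$, with $C$ determined by $X$ and $X'$. Take $\epsilon$ small.

(b) Let $j_i=\deg e_i$ and $0<\tau<1$. By (5.1), $P+\tau^{m-j_i}X_i$ is $C_X\epsilon$-feasible. Transform the problem by $F\mapsto\tau^{-m}F(\tau\,\cdot)$, that is, by $\omega(\tau)T_{0,\tau}$.

This map does not decrease singular values, and it multiplies feasibility constants by at most $\tau^{-m}$. It sends $\tau^{m-j_i}X_i$ to $e_i+O(\tau)$. So the new problem carries $\big((e_i),C_X(\tau+\epsilon\tau^{-m})\big)$.

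Choose $\tau$ small and then $\epsilon$ small. Since $\tau\le\omega(\tau)\le1$, a solution transforms back with bounds independent of $\omega$.

(c) For a test set, take solutions $F^\pm$ with $\|F^\pm-(P\pm e)\|_B\le\epsilon$. Put $F^0=(F^++F^-)/2$ and $F^1=(F^+-F^-)/2$. For small $\tau>0$, define
$$F=\Big(F^0+\tau z_jF^1,\ \sqrt{1-\tau^2z_j^2}\;F^1\Big).$$
This is a solution on the test set, because
$$FF^*=\tfrac12(1+\tau z_j)F^+(F^+)^*+\tfrac12(1-\tau z_j)F^-(F^-)^*.$$
Thus the jet $(P+\tau z_je,\,e)$ is $C_X(\tau^2+\epsilon)$-feasible.

By Lemma 4.2 we may assume that $P+\tau z_je$ is also $C_X(\tau^2+\epsilon)$-feasible. So are the jets $P+\tau X_i$, by (5.1). After multiplication by $1/\tau$, the problem carries $\big((X,z_je),C_X(\tau+\epsilon/\tau)\big)$. Again choose $\tau$ small and then $\epsilon$ small. ∎

Let $X$ have label $\mathcal A$. Choose a basis of $\operatorname{span}X$ adapted to the order of vanishing at $0$. Its lowest-degree terms are independent and span a graded subspace $L$ with the same label.

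Let $\mathcal E$ be the list consisting of an orthonormal homogeneous basis of $L$ and its negatives. By (a) and (b), it suffices to prove that $\mathcal E$ is tame.

If some $e\in\mathcal E$ of degree less than $m$ has $z_je\notin L$, then $(\mathcal E,z_je)$ has an easier label, and (c) applies. We may therefore assume that there is no such $e$.

The graded space $V=L^\perp\subset\mathcal V$ is then closed under differentiation. Consequently,
$$T_{x,r}V=V\quad\text{for all }x,r.\tag{5.2}$$

### 5.2. A Compact Family of Easier Lists

Let $\pi:\mathcal V\to L$ be the orthogonal projection, and set $\Lambda_x=\pi T_{x,1}$. By (5.2), the kernel of $\Lambda_x$ is $V$. On $L$, the map $\Lambda_x$ is the identity plus a map that lowers degrees. So there is a universal $A_0\ge1$ such that, in operator norm,
$$\|T_{x,1}\|\le A_0/2,\qquad\|(\Lambda_x|_L)^{-1}\|\le A_0\qquad(x\in B).$$
Put $b=1/(20DA_0^2)$.

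For $0\le j\le m$, let $\mathcal X_j(A,\kappa)$ be the compact set of lists $\big((u_e)_{e\in\mathcal E,\ \deg e\le j},\,v\big)$ satisfying
$$\pi u_e=be,\qquad|u_e|\le A,\qquad|v|=1,\qquad\operatorname{dist}(v,\pi_{\le j}V)\le\kappa.$$

For $\kappa=0$, such a list has label easier than $\mathcal A$. Indeed, for $i\le j$, the map $\pi$ sends the degree-$i$ truncation of its span onto $\pi_{\le i}L$. For $i=j$, the kernel contains $v\ne0$.

By compactness and openness, the labels remain easier for some $\kappa=\kappa_j(A)\in(0,1)$. Define
$$A_{j+1}=A_j/\kappa_j(A_j),\qquad\mathcal X=\bigcup_{j=0}^m\mathcal X_j\big(A_j,\kappa_j(A_j)\big).$$

Every list in $\mathcal X$ is tame. A problem carrying $(X,\epsilon)$ also carries $(X',2\epsilon)$ when $X'$ is within $c\epsilon$ of $X$. A finite covering of $\mathcal X$ therefore gives $\epsilon_*>0$ and $\Theta_*\ge\Theta_{\ell+1}$ such that:

**(IH)** A problem carrying $(X,\epsilon_*)$ for some $X\in\mathcal X$ is $\Theta_*$-solvable.

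## 6. Auxiliary Jets

Through §8, fix a problem with base $P$ that carries $(\mathcal E,\epsilon)$. Constants may now depend on $L$, but not on $\epsilon$ or on the problem. We take $\epsilon$ small relative to these constants and prove that the problem is $C$-solvable.

Put $r_0=1/(4\Theta_*)$ and $B'=B(0,r_0)$. Points $x,y,z$ below lie in $B'$. By (2.1), $|Q|\le C|Q|_{x,r}$ for $r\le1$.

### 6.1. The Scale at Which the Rank Grows

By (Γ1), for each $x$ and each $e\in\mathcal E\cup\{0\}$ there is
$$Q_e\in\Gamma(x,C_0\epsilon)\quad\text{with}\quad|Q_e-P-e|\le C_0\epsilon.$$
For $a\ge1$, define
$$\mathcal S(x,a)=\{G(Q):\ Q\in\Gamma(x,aC_0\epsilon),\ |Q-P|\le a\}.$$
By (2.4) and (3.1), this set is convex, and
$$\text{each }G\in\mathcal S(x,a)\text{ satisfies }G\le a^2G'\text{ for some }G'\in\mathcal S(x,2).\tag{6.1}$$
One can take $G'=a^{-2}G+(1-a^{-2})G(Q_0)$.

Set
$$\beta(x,r)=\sup\{\sigma_{\ell+1}(T_{x,r}Q):\ G(Q)\in\mathcal S(x,2)\}.$$
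For $r\le s$ we have $\beta(x,s)\le\beta(x,r)\le(s/r)^{m+1}\beta(x,s)$. In particular, $\beta$ is continuous in $r$. Moreover,
$$\beta(y,r)\le C\big(\beta(x,r)+\epsilon\big)\qquad(|x-y|\le r\le1).\tag{6.2}$$

To prove (6.2), take $Q\in\Gamma(y,2C_0\epsilon)$ with $|Q-P|\le2$. By (Γ2), some $\tilde Q$ has $|\tilde Q-Q|_{x,r}\le C\epsilon$ and $G(\tilde Q)\in\mathcal S(x,2C_0)$. Then (6.1) gives $\sigma_{\ell+1}(T_{x,r}\tilde Q)\le C\beta(x,r)$. Now apply (2.1).

If $\beta(0,1)>\epsilon^{3/4}$, then (Γ3) gives a $C\epsilon$-feasible jet $Q$ with $|Q-P|\le2$ and $\sigma_{\ell+1}(Q)>\epsilon^{3/4}$. The Rank Lemma for $\ell+1$ then finishes the proof.

So assume $\beta(0,1)\le\epsilon^{3/4}$. By (6.2), $\beta(y,r_0)\le C\epsilon^{3/4}<\sqrt\epsilon$ for all $y$.

Choose $\eta\in(0,r_0]$ so that no ball of radius $\eta$ contains two points of $E$. Define
$$\rho(x)=\max\Big(\eta,\ \sup\{s-|x-y|:\ \beta(y,s)>\sqrt\epsilon\}\Big).$$
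This function is $1$-Lipschitz and at most $r_0$. It satisfies
$$\beta(x,\rho(x))\le\sqrt\epsilon,\qquad\text{and}\qquad\beta(x,\rho(x))\ge c\sqrt\epsilon\ \text{ if }\rho(x)>\eta.\tag{6.3}$$

The first inequality follows by taking $y=x$ and using continuity. For the second, choose $y,s$ with $\beta(y,s)>\sqrt\epsilon$ and $s-|x-y|>\rho(x)/2$. Then $\beta(x,s)\ge c\sqrt\epsilon$ by (6.2), and $\rho(x)<2s$.

### 6.2. Nearly Convex Sets of Jets

**Lemma 6.1.** *For each $x$ there is a projection $\Pi_x$ of $\mathcal P$ of rank $\ell$ such that*
$$|Q-\Pi_xQ|_{x,r}\le C\sqrt\epsilon\qquad\big(G(Q)\in\mathcal S(x,2C_0),\ r\ge\rho(x)\big).$$

*Proof.* Use the Euclidean norm $|\cdot|_{x,\rho(x)}$ to regard Gram forms as operators on $\mathcal P$. Let $G_0$ maximize $\det(G+\epsilon I)$ on the closure of $\mathcal S(x,2)$.

For $G\in\mathcal S(x,2)$, differentiate along the segment from $G_0$ to $G$. This gives
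$$\operatorname{tr}\big((G_0+\epsilon I)^{-1}(G+\epsilon I)\big)\le D.$$
Hence $G\le D(G_0+\epsilon I)$.

By (6.3), all but the $\ell$ largest eigenvalues of $G_0$ are at most $\epsilon$. Let $\Pi_x$ be the orthogonal projection onto $\ell$ leading eigenvectors. Then $\operatorname{tr}((I-\Pi_x)G)\le2D^2\epsilon$ on $\mathcal S(x,2)$. Conclude by (6.1) and (2.1). ∎

Let $\mathcal R(x)$ be the set of $R\in\mathcal V$ such that $R=\Pi_xQ$ for some $Q$ with $G(Q)\in\mathcal S(x,2C_0)$. Here zero columns are appended to $R$ as usual.

Equivalently, $R\in\mathcal R(x)$ when $G(R)$ lies in the convex set $(\Pi_x\otimes\Pi_x)\mathcal S(x,2C_0)$. We record three properties, valid for $\rho(x)\le r\le1$.

**(R1) Feasibility.** If $R\in\mathcal R(x)$ and $B(x,r)\subset B$, then $T_{x,r}R$ is $C\sqrt\epsilon$-feasible for the rescaled data. This follows from (Γ3) and Lemma 6.1.

**(R2) Reduction to $\ell$ columns.** Let $Q=(Q',Q'')$ satisfy $G(Q)\in\mathcal S(x,2C_0)$ and $|Q-P|\le2$. Then $\sigma_\ell(\Pi_xQ')\ge1/(2\epsilon)$. So $\Pi_xQ$ has a compression $Q^\flat\in\mathcal R(x)$. By Lemmas 4.1 and 6.1,
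$$|Q^\flat-Q'|_{x,r}\le C\sqrt\epsilon\,\big(1+|Q''|_{x,r}\big).$$

**(R3) Averaging.** Let $R_i\in\mathcal R(x)$ satisfy $|R_i-P|\le4$, and let $t_i\ge0$ have sum $1$. Define their *average* $R(t)$ to be the compression of their mixture. It depends continuously on the weights. Its Gram form is $\sum t_iG(R_i)$, so it lies in $\mathcal R(x)$. For any $Y\in\mathcal V$,
$$\Big|R(t)-\sum t_iR_i\Big|_{x,r}\le C\epsilon\sum t_i|R_i-Y|_{x,r}.$$

For this estimate, put $\bar R=\sum t_iR_i$ and apply Lemma 4.1 to the blocks $\sqrt{t_i}(R_i-\bar R)$. Then use $\sum t_i|R_i-\bar R|_{x,r}\le2\sum t_i|R_i-Y|_{x,r}$.

### 6.3. Normalized Jets

We use Brouwer's theorem in the following form. Suppose that a continuous map from $\{\xi\in L:|\xi|\le\tau\}$ to $L$ moves each point by at most $\tau/2$. Then it takes every value of norm at most $\tau/2$.

For $\xi\in L$ and $e\in\mathcal E$, put $t_e(\xi)=\max(\langle\xi,e\rangle,0)$. Then $\sum t_e(\xi)e=\xi$ and $\sum t_e(\xi)\le D|\xi|$, because $\dim L\le D^2$.

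**Lemma 6.2.** *For each $x$ there are $P^x$ and $P^x_e$ $(e\in\mathcal E)$ in $\mathcal R(x)$, all within distance $1$ of $P$, such that*
$$P^x\in P+V,\qquad\Lambda_x(P^x_e-P^x)=be.$$
*Moreover, $P^x=\Pi_xQ^x$ for a jet $Q^x$ with $G(Q^x)\in\mathcal S(x,2)$ and*
$$\sigma_{\ell+1}(T_{x,\rho(x)}Q^x)\ge c\,\beta(x,\rho(x)).$$

*Proof.* Choose $Q_\sharp\in\Gamma(x,2C_0\epsilon)$ with $|Q_\sharp-P|\le2$ that attains at least half of $\beta(x,\rho(x))$.

For $|\xi|\le1/(2D)$, let $R(\xi)$ be the average that gives weight $t_e(\xi)$ to each $Q_e^\flat$, weight $b$ to $Q_\sharp^\flat$, and the remaining weight to $Q_0^\flat$. By (R2) and (R3) with $r=1$,
$$|R(\xi)-P-\xi|\le2b+C\sqrt\epsilon\le3b.$$
In particular, $|R(\xi)-P|\le1$.

The map $\xi\mapsto(\Lambda_x|_L)^{-1}\Lambda_x(R(\xi)-P)$ moves points by at most $3A_0^2b\le1/(4D)$. By Brouwer's theorem, $\Lambda_x(R(\xi)-P)$ takes the values $0$ and $be$. This defines $P^x$ and $P^x_e$.

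Let $Q^x$ be the mixture of $Q_e,Q_\sharp,Q_0$ with the weights used for $P^x$. Then $G(\Pi_xQ^x)=G(P^x)$, so after a rotation $\Pi_xQ^x=P^x$. The last assertion follows from $G(Q^x)\ge bG(Q_\sharp)$. ∎

## 7. The CZ Lengthscale and Local Solutions

### 7.1. Inconsistency Produces an Easier Label

**Lemma 7.1.** *There is a constant $H_0$ with the following property. Let $\rho(x)\le r\le s\le1$, with $B(x,r)\subset B$. Suppose that $R\in\mathcal R(x)$ has $|R-P|\le2$, and that $w=T_{x,s}(R-P^x)$ satisfies*
$$|w|\ge H_0,\qquad|\pi w|\le1.$$
*Then the data rescaled from $B(x,r)$, with base $T_{x,r}P^x$, form a $\Theta_*$-solvable problem.*

*Proof.* Call $u\in\mathcal V$ *available* if
$$u=\lambda T_{x,r}(\tilde R-P^x)$$
for some $\lambda\in[0,1]$ and some $\tilde R\in\mathcal R(x)$ with $|\tilde R-P|\le4$.

Suppose that $u$ is available and $|u|\le A_m$. Average $\tilde R$ and $P^x$ with weights $\lambda$ and $1-\lambda$. By (R3) with $Y=P^x$, and by (R1), the jet $T_{x,r}P^x+u$ is $C\sqrt\epsilon$-feasible. This includes $u=0$.

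Also $\sigma_\ell(T_{x,r}P^x)\ge c/\epsilon$, by (2.1). By (IH), it therefore suffices to find a list in $\mathcal X$ whose entries are available.

For $e\in\mathcal E$ and $0<t\le1$, define
$$\lambda_e(t)=t^{m-\deg e}\omega(t)\le1,\qquad u_e(t)=\lambda_e(t)\,T_{x,t}(P^x_e-P^x).$$
Each $u_e(r)$ is available, and $|u_e(1)|\le A_0$. The degree-$i$ part of $u_e(t)$ is $t^{i-\deg e}$ times that of $u_e(1)$. Consequently:

- $\pi u_e(t)=be$;
- the parts of degree at least $\deg e$ have total norm at most $A_0$;
- the parts of lower degree lie in $V$, and their norms do not increase with $t$.

*Case 1: $|u_e(r)|>A_{\deg e}$ for some $e$.* Take such an $e$ of least degree. That degree is positive; call it $j+1$.

The vector $v=u_e(r)/|u_e(r)|$ is available. Its distance from $\pi_{\le j}V$ is at most $A_0/A_{j+1}\le\kappa_j(A_j)$. Together with the $u_{e'}(r)$ for $\deg e'\le j$, it forms a list in $\mathcal X$.

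*Case 2: $|u_e(r)|\le A_{\deg e}$ for every $e$.* Then $|u_e(s)|\le2A_m$. Let $\tau=1/(2DA_m)$, and take $H_0=12/(b\tau)$.

For $\xi\in L$ with $|\xi|\le\tau$, let $R(\xi)$ be the average that gives weight $3/|w|$ to $R$, weight $t_e(\xi)\lambda_e(s)$ to each $P^x_e$, and the remaining weight to $P^x$. Then $|R(\xi)-P|\le3$. By (R3),
$$w(\xi):=T_{x,s}(R(\xi)-P^x)=\frac{3w}{|w|}+\sum_et_e(\xi)u_e(s)+O(\epsilon).$$

The sum has norm at most $1$, so $|w(\xi)|\ge1$. Moreover,
$$|b^{-1}\pi w(\xi)-\xi|\le\frac3{bH_0}+C\epsilon\le\frac\tau2.$$
By Brouwer's theorem, $\pi w(\xi)=0$ for some $\xi$.

For this $\xi$, (5.2) and (2.1) show that $T_{x,r}(R(\xi)-P^x)$ lies in $V$ and has norm at least $1$. Its normalization $v$ is therefore available. Together with all the $u_e(r)$, it forms a list in $\mathcal X_m(A_m,0)\subset\mathcal X$. ∎

### 7.2. The Lengthscale

Let $H$ be a large constant, to be fixed in the next proof. Call $(y,s)$ *inconsistent* if $\rho(y)\le s\le r_0$ and
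$$|P^y-P^z|_{y,s}>H\quad\text{for some }z\text{ with }|z-y|\le s.$$
Define
$$\delta(x)=\max\Big(\rho(x),\ \sup\{2s-|x-y|:\ (y,s)\text{ inconsistent}\}\Big).$$
This function is $1$-Lipschitz, and $\eta\le\delta\le2r_0$. We have
$$|P^y-P^z|_{y,s}\le C\qquad\text{for }s=|y-z|+\delta(y).\tag{7.1}$$

Indeed, if $s\le r_0$, then $(y,s)$ is not inconsistent, since otherwise $\delta(y)\ge2s$. If $s>r_0$, use $|P^y-P^z|\le2$.

### 7.3. Local Solutions

**Lemma 7.2.** *For each $x\in B'$ there is a solution $F^x$ on $B(x,\delta(x))$, with at most $C$ columns, such that $\|F^x-P^x\|_{x,\delta(x)}\le C$.*

*Proof.* It suffices to find such a solution of bounded rank. We can then rotate the columns after the first $\ell$, which does not affect the estimate. Put $r=\Theta_*\delta(x)\le1/2$, so that $B(x,r)\subset B$.

*Case 1: $\delta(x)>\rho(x)$.* Choose an inconsistent pair $(y,s)$ with $2s-|x-y|>\delta(x)/2$, and let $z$ be as in its definition. Put $s'=4\Theta_*s$. Then $r\le s'\le1$. The numbers $|x-y|$, $|x-z|$, $\rho(y)$ and $\rho(z)$ are all at most $3s\le s'$.

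By (2.1), $|P^y-P^z|_{x,s'}\ge cH$, with $c$ independent of $H$. So one point $y'\in\{y,z\}$ satisfies
$$|P^{y'}-P^x|_{x,s'}\ge cH/2.$$
Fix $H$ so that $cH/2\ge H_0+1$.

Apply (Γ2) to $Q^{y'}$ and use Lemma 6.1 at $y'$. We obtain $Q\in\Gamma(x,2C_0^2\epsilon)$ with $|Q-P^{y'}|_{x,s'}\le C\sqrt\epsilon$. In particular, $|Q-P|\le2$ and $|Q''|_{x,s'}\le1$.

By (R2), the jet $R=Q^\flat\in\mathcal R(x)$ satisfies $|R-P^{y'}|_{x,s'}\le C\sqrt\epsilon\le1$ and $|R-P|\le2$. Since $P^{y'}-P^x\in V$, Lemma 7.1 applies with the scales $r\le s'$. It gives the required solution on $B(x,r/\Theta_*)=B(x,\delta(x))$.

*Case 2: $\delta(x)=\rho(x)>\eta$.* By (6.3), Lemma 6.2 and (2.1),
$$\sigma_{\ell+1}(T_{x,r}Q^x)\ge c\sqrt\epsilon.$$
By (Γ3), the jet $T_{x,r}Q^x$ is $C\epsilon$-feasible. The Rank Lemma for $\ell+1$ gives a solution of bounded rank near $Q^x$, on a ball containing $B(x,\delta(x))$. By Lemma 6.1, $|Q^x-P^x|_{x,\delta(x)}\le C$, so this solution is as required.

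*Case 3: $\delta(x)=\eta$.* If $B(x,\eta)$ misses $E$, take $F^x=P^x$. Otherwise it contains exactly one point $p\in E$.

Since $Q^x\in\Gamma(x,2C_0\epsilon)$, there is a solution $F$ on $\{p\}$ with $J_xF=Q^x$ and $[F]_B\le C\epsilon$. Take $F^x=J_pF$, which has rank at most $D$. The estimate follows from (2.2) and Lemma 6.1. ∎

## 8. A Partition of Unity

Choose a maximal family of points $x_\nu\in B'$ for which the balls $B(x_\nu,\delta_\nu/20)$ are disjoint, where $\delta_\nu=\delta(x_\nu)$. Since $\delta$ is $1$-Lipschitz, the balls $B(x_\nu,\delta_\nu/4)$ cover $B'$.

Put $B_\nu=B(x_\nu,\delta_\nu/2)$. Intersecting balls $B_\nu$ have comparable radii, so each meets at most $C$ others. Hence the indices split into classes $I_1,\dots,I_p$, with $p\le C$, such that the balls within a class are disjoint.

Normalizing standard cutoffs gives smooth functions $\theta_\nu$ on $B'$, supported in $B_\nu$, with
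$$\sum\theta_\nu^2=1,\qquad|\partial^\alpha\theta_\nu|\le C\delta_\nu^{-|\alpha|}\quad(|\alpha|\le m+1).$$
Write $F_\nu=F^{x_\nu}$ and $\bar F=\sum\theta_\nu^2F_\nu$. Define
$$F=\Big(\bar F,\ \sum_{\nu\in I_1}\theta_\nu(F_\nu-\bar F),\ \dots,\ \sum_{\nu\in I_p}\theta_\nu(F_\nu-\bar F)\Big).$$

This matrix has at most $C$ columns. At each point, at most one term from each class is nonzero. So (2.3) gives $FF^*=\sum\theta_\nu^2F_\nu F_\nu^*$, and $F$ is a solution on $B'$.

We estimate $F$ on $U=B(0,r_0/2)$. Let $y\in U$. The ball $B(y,\delta(y)/10)$ lies in $B'$ and meets at most $C$ of the $B_\nu$. For each such $\nu$, it lies in $B(x_\nu,\delta_\nu)$, and $\delta_\nu$ is comparable to $\delta(y)$.

Lemma 7.2 and (7.1) give $\|F_\nu-P^y\|_{y,\delta(y)/10}\le C$ for these $\nu$. The bounds on $\theta_\nu$ then give
$$\|F-P^y\|_{y,\delta(y)/10}\le C.\tag{8.1}$$
As $|P^y-P|\le1$, the derivatives of $F-P$ up to order $m$ are bounded by $C$ on $U$.

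Let $|\alpha|=m$ and $y,z\in U$. If $|y-z|<\max(\delta(y),\delta(z))/10$, then (8.1) gives
$$|\partial^\alpha F(y)-\partial^\alpha F(z)|\le C\omega(|y-z|).$$
Otherwise, (8.1) and (7.1) give
$$|\partial^\alpha F(y)-\partial^\alpha F(z)|\le C\omega(\delta(y))+|\partial^\alpha(P^y-P^z)|+C\omega(\delta(z))\le C\omega(|y-z|).$$

Thus $\|F-P\|_U\le C$, and the problem is $C$-solvable. This proves that $\mathcal E$ is tame and completes the induction on labels. By §4.3, the Rank Lemma holds for every $\ell$.

## 9. Proofs of the Main Theorems

### 9.1. Theorem 1 for Finite $E$

We may take $M=1$. For the data in any ball of radius $1$, the zero jet is $1$-feasible. The Rank Lemma for $0$ therefore gives, on each ball of radius $1/\Theta_0$, a solution with norm and rank at most $\Theta_0$. After rotation it has at most $\Theta_0$ columns.

Take such solutions $F_\nu$ on a lattice of balls covering $\mathbb R^n$, with cutoffs satisfying $\sum\theta_\nu^2=1$. Divide the balls into boundedly many classes $I_i$ of disjoint balls. Let $F$ be the matrix whose blocks are $\sum_{\nu\in I_i}\theta_\nu F_\nu$.

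Then $FF^*=\sum\theta_\nu^2F_\nu F_\nu^*\in K$ on $E$. The norm of $F$ and its number of columns are universally bounded.

### 9.2. Passage to Infinite $E$

By the Arzelà–Ascoli theorem, the functions with $N$ columns and $\|F\|\le CM$ form a compact set for locally uniform convergence. Each condition $F(x)F(x)^*\in K(x)$ defines a closed subset. By §9.1, finitely many of these subsets always intersect. Hence they all do, which proves Theorem 1. ∎

### 9.3. Proof of Theorem 2

For (a), take $K(x)=\{F(x)F(x)^*\}$. Given a finite set $S$, project the rows of $F$ orthogonally onto the finite-dimensional span of their values on $S$. This gives a function $F^S$ for Theorem 1, with $\|F^S\|\le\|F\|$.

For (b), let $f=|F|^2$ with $F\in C^m$. An $n$-manifold has a locally finite cover by sets $U_\nu$, relatively compact in coordinate charts, that splits into $n+1$ families of disjoint open sets. Choose subordinate smooth functions with $\sum\theta_\nu^2=1$.

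In a chart, $F$ agrees on $U_\nu$ with a compactly supported $C^m$ function. That function lies in $C^{m,\omega}$ for some modulus $\omega$. By (a), $f=|F_\nu|^2$ on $U_\nu$, where $F_\nu\in C^m$ has $N$ entries. The number $N$ does not depend on $\omega$.

Summing $\theta_\nu F_\nu$ within each family expresses $f$ as a sum of $(n+1)N$ squares. ∎

### 9.4. Proofs of Theorem 3 and Corollary 1

Necessity follows from Taylor's theorem and the uniform continuity of the derivatives of $F$ on a ball containing $E$.

Conversely, fix $M$ and functions $h_i(\gamma_1,\dots,\gamma_i)>0$ that make $\Phi$ true. For $j\ge0$, let $a_j$ be the minimum of $2^{-j}$ and of all values of these functions with arguments in $\{1,\frac12,\dots,2^{-j}\}$. Then $a_j>0$ and $a_j$ decreases to $0$. Define the modulus
$$\omega(t)=\sum_{j\ge0}2^{-j-1}\min(1,t/a_{j+1}).$$

Let $S\subset E$ have at most $k^\#$ points. To each distance $0<t\le a_0$ occurring in $S$, assign the index $j$ with $a_{j+1}<t\le a_j$. Arrange these indices as $j_1\le\dots\le j_q$, inserting zeros at the start if necessary.

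Apply $\Phi$ with $\gamma_i=2^{-j_i}$. Then $h_i\ge a_{j_i}$. A pair at distance $t$ with index $j$ therefore has $\Delta\le2^{-j}\le2\omega(t)$. A pair at distance $t>a_0$ has $\Delta\le M\le2M\omega(t)$.

The Whitney–Glaeser theorem now supplies the functions $F^S$ required by Theorem 1. This proves Theorem 3.

After a common rotation, the jets in $\Phi$ have at most $Dk^\#$ columns. For polynomial data on the unit ball, the criterion is thus an explicit first-order formula in the coefficients. Corollary 1 follows from Tarski's quantifier elimination. ∎

## 10. An Example in the Plane

### 10.1. Proof of Proposition 1

Use coordinates $(x,y)$. For $j\ge1$, set
$$x_j=2^{-j},\qquad r_j=x_j/10,\qquad h_j=r_j^{(2s-1)/3}.$$
Since $s>2$, we have $h_j/r_j\to0$ and $r_j^{s-1}/h_j\to0$.

Let $0\le\chi\le1$ be smooth, supported in the unit disc, and equal to $1$ near the origin. Define
$$f=y^4+\sum_j\chi\Big(\frac{x-x_j}{r_j},\frac y{r_j}\Big)\big(3h_j^4-4h_j^3y\big).$$
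The derivatives of order $k$ of the $j$-th summand are $O(r_j^{2s-k})$, and the discs of radius $3r_j$ about $(x_j,0)$ are disjoint. Hence $f\in\mathcal C^{2s}$.

At each point, $f$ is a convex combination of $y^4$ and a polynomial
$$y^4-4h_j^3y+3h_j^4=(y-h_j)^2(y^2+2h_jy+3h_j^2).$$
So $f\ge0$.

Suppose that $f=|F|^2$ near the origin, with $F\in\mathcal C^s$. For large $j$, the factorization gives
$$|\partial_yF(x_j,h_j)|=\sqrt6\,h_j.$$

Near $p_j=(x_j+2r_j,0)$ we have $|F|=y^2$, so $F$ and $\partial_yF$ vanish on the axis there. The Taylor polynomial of $F$ at $p_j$ is therefore $y^2R_j$, where $|R_j(p_j)|=1$ and the coefficients of $R_j$ are uniformly bounded. Taylor's theorem gives
$$|\partial_yF(x_j,h_j)|=2h_j+O(h_jr_j+r_j^{s-1})=(2+o(1))h_j.$$
This is a contradiction. ∎

### 10.2. Epilogue

The number $k^\#$ is explicit, but our proof gives no useful estimate for $C$ or $N$. It would be interesting to know the true growth of the Pythagoras number of $C^m(\mathbb R^n)$. We have also not characterized sums of squares of $C^\infty$ functions.
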